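\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\ind}{\mathbb I}
\newcommand{\ux}{\underline{x}}
\newcommand{\Ball}{{\sf B}}
\newcommand{\bm}{\overline{m}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ncon}{\not\leftrightarrow}

\begin{document}
\title{The weak limit of Ising models on arbitrary\\ locally convergent graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_n$ be any sequence of finite graphs that converges locally to a random rooted graph. We prove that, at every temperature, the zero-field ferromagnetic Ising measure on $G_n$ converges locally to the symmetric mixture of the plus and minus measures of the limit. The limit need not be a tree, no temperature is excluded, and nothing is assumed about the degrees. On expanders, the measure conditioned on positive magnetization converges to the plus measure. We also determine exactly which sequences have this property in a way that survives the deletion of $o(n)$ vertices. The proofs rest on an inequality valid for all finite graphs: imposing plus boundary conditions at distance $r$ changes the average edge correlation by $O(r^{-1/9})$.
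\end{abstract}

\section{Introduction}

Given a finite graph $G=(V,E)$, an inverse temperature $\beta>0$ and a field $B\ge0$, the \emph{ferromagnetic Ising measure} assigns to $\ux\in\{+1,-1\}^V$ the probability
\begin{equation}\label{eq:Ising}
\mu(\ux)=\frac1{Z(\beta,B)}\exp\Big\{\beta\sum_{(i,j)\in E}x_ix_j+B\sum_{i\in V}x_i\Big\}.
\end{equation}
Suppose that graphs $G_n$ converge locally to an infinite graph. For $B=0$ and large $\beta$ the limit graph may carry uncountably many Gibbs measures, and one would like to know which of them describes the measure $\mu_n$ on $G_n$ near a typical vertex.

Montanari, Mossel and Sly \cite{MMS} answered this question for $k$-regular graphs converging to the $k$-regular tree. With $\nu_+$ and $\nu_-$ the plus and minus measures of the limit, they showed that
\begin{equation}\label{eq:R1}
\mu_n\longrightarrow\tfrac12\nu_++\tfrac12\nu_-\,.
\end{equation}
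For expanders they also showed that the measure $\mu_{n,+}$, conditioned on $\sum_ix_i>0$, satisfies
\begin{equation}\label{eq:R2}
\mu_{n,+}\longrightarrow\nu_+\,.
\end{equation}
Basak and Dembo \cite{BD} extended both statements to uniformly sparse graphs converging to a random tree, provided that $\beta$ is a continuity point of the energy of $\nu_+$. This proviso excludes a first-order transition at $\beta$. They verified it for Galton--Watson trees of minimum degree at least three and $\beta$ outside an explicit interval, and expected it for Galton--Watson trees in general.

Beyond trees, the corresponding continuity is known for transitive unimodular graphs. It is due to Bodineau \cite{Bod} and Raoufi \cite{Rao} in the amenable case (see also \cite{ADS}) and to Hutchcroft \cite{Hut} in the nonamenable case. These proofs use the symmetry of the graph, together with either amenability or a spectral gap. For Potts models with three or more states the question has a different answer: a first-order transition occurs already on regular tree-like graphs, and there the limit depends on the sequence \cite{BDS,DZ}.

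We prove that \eqref{eq:R1} holds for \emph{every} locally convergent sequence and \emph{every} $\beta$. We prove \eqref{eq:R2} in the same generality under a condition weaker than expansion, and show that this condition is necessary if the conclusion is to be insensitive to $o(n)$ vertices. As by-products, the continuity hypothesis of \cite{BD} always holds, and the concentration theorem of \cite{MMS} holds with exponentially small error probabilities.

\section{Definitions and main results}

\subsection{Locally convergent graphs}

Graphs are simple and locally finite. The graph $G_n=(V_n,E_n)$ has $n$ vertices, where $n$ runs through an infinite set of integers. We write $\Ball_i(t)$ for the ball of radius $t$ about $i$, viewed either as a vertex set or as a rooted induced subgraph.

\begin{definition}
The sequence $\{G_n\}$ \emph{converges locally} to a random connected rooted graph $(G,o)$ if, for every $t$, the ball of radius $t$ about a uniformly random vertex of $G_n$ converges in law to $\Ball_o(t)$.
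\end{definition}

Expectation over $(G,o)$ is denoted by $\E$. Local convergence implies that, for every $t$,
\begin{equation}\label{eq:tight}
\lim_{K\to\infty}\limsup_{n\to\infty}\frac1n\,\#\{i\in V_n:|\Ball_i(t)|>K\}=0 .
\end{equation}
The sequence is \emph{uniformly sparse} if the degree of a uniformly random vertex is uniformly integrable. We assume this only where we say so.

\subsection{Local weak convergence}

Unless stated otherwise $\beta>0$ is fixed and $B=0$. Put $x_A=\prod_{i\in A}x_i$, so that $x_e=x_ux_v$ for an edge $e=\{u,v\}$. Put $M_S=\sum_{i\in S}x_i$ and $M=M_{V_n}$. Let $\mu_n$ be the Ising measure on $G_n$, and let $\mu_{n,+}=\mu_n(\,\cdot\,|M>0)$.

For $r\ge1$, let $\gamma_i^r(\,\cdot\,|\ux)$ be the Ising measure on $\Ball_i(r)$ with the spins at distance $r$ from $i$ frozen to their values in $\ux$. We write $\gamma_i^rf$ for the function $\ux\mapsto\gamma_i^r(f|\ux)$, and $\pi\gamma_i^r$ for the average of $\gamma_i^r(\,\cdot\,|\ux)$ over $\ux\sim\pi$. The choices $\ux\equiv\pm1$ give measures $\nu^r_{i,\pm}$, and we set
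\[
\nu^r_{i,q}=(1-q)\nu^r_{i,+}+q\,\nu^r_{i,-},\qquad m_i^r=\nu^r_{i,+}(x_i),\qquad m^r(S)=\sum_{i\in S}m_i^r .
\]
On the limit graph $G$, the measures $\nu^r_{o,\pm}$ converge as $r\to\infty$ to Gibbs measures $\nu_\pm$, and $m_i^r$ decreases to $m_i=\nu_+(x_i)$. Let $\bm=\E\,m_o$. Then
\begin{equation}\label{eq:mbar}
\lim_{r\to\infty}\lim_{n\to\infty}\frac1n\,m^r(V_n)=\bm .
\end{equation}
Finally, $\|\pi-\pi'\|_{i,t}$ is the total variation distance between the marginals of $\pi$ and $\pi'$ on $\Ball_i(t)$.

\begin{definition}\label{def:conv}
Probability measures $\pi_n$ on $\{+1,-1\}^{V_n}$ \emph{converge locally in probability} to $(1-q)\nu_++q\nu_-$ if, for every $t$,
\[
\lim_{r\to\infty}\limsup_{n\to\infty}\frac1n\sum_{i\in V_n}\|\pi_n-\nu^r_{i,q}\|_{i,t}=0 .
\]
\end{definition}

When the limit is a regular tree, this is the strongest of the three modes of convergence in \cite{MMS}. In general it implies the convergence used in \cite{BD}, because $\nu^r_{i,q}$ is a function of $\Ball_i(r)$.

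For $S\subseteq V_n$, let $\partial S$ be the set of \emph{endpoints} of the edges joining $S$ to $V_n\setminus S$. The next condition says that a small cut cannot separate two macroscopic magnetized regions.

\begin{definition}\label{def:indiv}
The sequence $\{G_n\}$ is \emph{indivisible} at $\beta$ if for every $\delta>0$ there are $\lambda>0$ and $r\ge1$ such that, for all large $n$ and all $S\subseteq V_n$,
\[
|\partial S|\le\lambda n\quad\Longrightarrow\quad\min\{m^r(S),\,m^r(V_n\setminus S)\}\le\delta n .
\]
\end{definition}

Since $m_i^r$ is nonincreasing in $r$, the radius $r$ may always be increased. The expanders of \cite{MMS} and \cite{BD} are indivisible at every $\beta$; see Section \ref{sec:remarks}.

\begin{thm}\label{thm:main}
Let $\{G_n\}$ converge locally to $(G,o)$, and let $\beta>0$.
\begin{enumerate}
\item[I.] $\mu_n$ converges locally in probability to $\frac12(\nu_++\nu_-)$.
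\item[II.] $\mu_{n,+}$ converges locally in probability to $\nu_+$ if and only if $\mu_n(|M|)/n\to\bm$. This is the case whenever $\{G_n\}$ is indivisible at $\beta$.
\item[III.] The sequence is indivisible at $\beta$ if and only if the convergence in II holds for every sequence obtained from $\{G_n\}$ by deleting $o(n)$ vertices.
\end{enumerate}
\end{thm}

Part I has a quantitative form. For an edge $e=\{u,v\}$ of a finite graph, let $\nu^r_{e,+}$ be the Ising measure conditioned on all spins outside $\Ball_u(r-1)\cup\Ball_v(r-1)$ being $+1$.

\begin{thm}\label{thm:rate}
Let $G=(V,E)$ be a graph on $n$ vertices, and let $\mu(\ux)\propto\exp\{\sum_eJ_ex_e\}$ with arbitrary couplings $J_e\ge0$. Let $F\subseteq E$, and suppose $J_e\ge b>0$ for $e\in F$. Then for every $r\ge1$,
\begin{equation}\label{eq:rate}
0\le\sum_{e\in F}\big[\nu^r_{e,+}(x_e)-\mu(x_e)\big]\le36\,|F|^{8/9}\Big(\frac{n}{r\sinh^2b}\Big)^{1/9}.
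\end{equation}
If $J_e\equiv\beta$ and all degrees are at most $\Delta$, then for all $r>t$,
\begin{equation}\label{eq:rate2}
\frac1n\sum_{i\in V}\big\|\mu-\tfrac12(\nu^r_{i,+}+\nu^r_{i,-})\big\|_{i,t}\le C(\beta,\Delta,t)\,r^{-1/9}.
\end{equation}
\end{thm}

The proof of Theorem \ref{thm:main} applies to a larger class of measures. Call $\{\pi_n\}$ \emph{admissible} if the relative entropy $D(\pi_n\|\mu_n)$ is $o(n)$. For instance, conditioning $\mu_n$ on events of probability $e^{-o(n)}$ gives an admissible sequence.

\begin{thm}\label{thm:cons}
Let $\{G_n\}$ converge locally to $(G,o)$.
\begin{enumerate}
\item[(a)] Every admissible sequence is locally a mixture of $\nu_+$ and $\nu_-$: for every $t$,
\[
\lim_{r\to\infty}\limsup_{n\to\infty}\frac1n\sum_{i\in V_n}\min_{q\in[0,1]}\|\pi_n-\nu^r_{i,q}\|_{i,t}=0 .
\]
If moreover $\{G_n\}$ is indivisible at $\beta$ and $\pi_n(M\ge0)=1$, then $\pi_n$ converges locally in probability to $\nu_+$.
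\item[(b)] Suppose $\{G_n\}$ is indivisible at $\beta$. For all $t$ and $\ve>0$ there is $c>0$ such that, for all large $n$ and all functions $f_i:\{+1,-1\}^{\Ball_i(t)}\to[-1,1]$,
\[
\mu_n\Big\{\Big|\frac{|M|}n-\bm\Big|\ge\ve\Big\}\le e^{-cn},\qquad
\mu_{n,+}\Big\{\Big|\sum_{i\in V_n}[f_i-\mu_{n,+}(f_i)]\Big|\ge\ve n\Big\}\le e^{-cn}.
\]
\item[(c)] Suppose $\{G_n\}$ is uniformly sparse. Then the energy $U(\beta)=\frac12\E\sum_{j\sim o}\nu_+(x_ox_j)$ is continuous on $[0,\infty)$, and $\frac1n\log Z_n(\beta,0)$ converges to the $C^1$ function $\log2+\int_0^\beta U$. The magnetization $\bm$ is continuous at every $\beta>0$ at which $\{G_n\}$ is indivisible.
\end{enumerate}
\end{thm}

\subsection{Examples and remarks}\label{sec:remarks}

\emph{Expanders.} The hypothesis used for \eqref{eq:R2} in \cite{BD}, which contains that of \cite{MMS}, is as follows. The sequence is uniformly sparse, and for each $\delta>0$ there is $\lambda'>0$ such that at least $\lambda'n$ edges leave every set $S$ with $\delta n\le|S|\le n/2$. By uniform sparsity there is $\lambda>0$ such that, for large $n$, any $\lambda n$ vertices meet fewer than $\lambda'n$ edges. Since $m_i^r\le1$, such a sequence is indivisible at every $\beta$.

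\emph{Random graphs.} Indivisibility is strictly weaker than expansion. A supercritical Erd\H os--R\'enyi graph is not an expander, because a positive fraction of its vertices lie in small components. These vertices have $m_i^r=0$ for large $r$. With high probability, the giant component cannot be split into two parts of size at least $\delta n$ by removing $\lambda(\delta)n$ edges \cite{LM}. Hence part II applies, in probability over the graph.

\emph{The random-cluster model.} In the Edwards--Sokal coupling, each edge with $x_e=1$ is opened independently with probability $1-e^{-2\beta}$. Part I therefore shows that the FK-Ising measure on $G_n$ always converges locally to the \emph{wired} measure of the limit.

\emph{Lattices.} Apply \eqref{eq:rate} to a box in $\mathbb Z^d$, with $F$ the edges in its middle half and $r$ comparable to its radius, and use monotonicity in the domain. It follows that, at every $\beta$, the plus and free energies at the centre of a box of radius $L$ differ by $O(L^{-1/9})$. Pei \cite{Pei} recently proved such a bound at $\beta_c$, with any exponent below $1/216$ for $d=3$, using the infrared bound.

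\emph{Limitations.} The average over vertices cannot be dropped: near the root of a deep finite regular tree, $\mu$ is the free measure. We do not claim that the exponent $1/9$ is optimal. The critical two-dimensional model, where the boundary effect on the energy has order $1/r$ \cite{HS}, shows that the best exponent is at most $1$.

\subsection{Proof strategy}

As in \cite{MMS,BD}, we first identify the energy and then deduce the local law from it. Those papers obtain the energy by differentiating the limiting free entropy, which is why continuity in $\beta$ is needed there. We estimate it directly.
\begin{enumerate}
\item In a field $B>0$, a boundary at distance $r$ has effect at most $1/(Br)$. This adapts an argument that Dembo and Montanari \cite{DM} gave for trees.
\item It remains to remove the field. By the switching lemma, as in \cite{ADS,Rao}, the effect of the field on $x_ux_v$ is controlled by a disconnection event for two random currents with sources at $u$ and $v$. We compare the field $2B$ with $B$, rather than with $0$. This lets us remove the two sources, one at a time, by the Cauchy--Schwarz inequality. This step is the main new ingredient.
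\item Without sources, the event says that $u$ and $v$ lie in distinct clusters that both meet a sparse set. It is unlikely by the argument of Aizenman, Kesten and Newman \cite{AKN,GGR}. The idea of running that argument for currents, viewed as percolation in a random environment, is Hutchcroft's \cite{Hut}. A finite-graph version, with a logarithmic loss, appears in \cite{Pei}.
\item An inequality of Lebowitz \cite{Leb} passes from the energy to all even observables. For part II we attach a local phase to each vertex, in the spirit of \cite{MMS,BD}. Disagreement of neighbouring phases is an even observable, and hence is rare.
\end{enumerate}

\section{Proof of the main theorem}

We use the following standard facts for ferromagnets with nonnegative fields; see \cite{FV,GHS}. Conditioning a spin to be $+1$ is the limit of an infinite field.
\begin{itemize}
\item (Griffiths) $\av{x_A}$ is nonnegative and nondecreasing in all couplings and fields, and $\av{x_Ax_{A'}}\ge\av{x_A}\av{x_{A'}}$.
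\item (FKG) The measure is stochastically increasing in the fields and in the boundary condition.
\item (GHS) The covariance $\av{x_u;x_v}$ is nonincreasing in each field. In particular $\av{x_u}$ is a concave function of a uniform field $B\ge0$.
\end{itemize}
We also note that if $\pi'$ stochastically dominates $\pi$, then a monotone coupling gives
\begin{equation}\label{eq:mono}
\|\pi-\pi'\|_{i,t}\le\frac12\sum_{j\in\Ball_i(t)}[\pi'(x_j)-\pi(x_j)].
\end{equation}
All lemmas of this section are proved in Section \ref{sec:lemmas}.

\subsection{The energy of a finite graph}

We work in the setting of Theorem \ref{thm:rate}. Write $\av{\,\cdot\,}_B$ for expectation after adding a uniform field $B$.

Join an extra vertex $g$ to every $v\in V$. A \emph{current} $\xi$ assigns a nonnegative integer to each edge of the enlarged graph. Its \emph{sources} are the vertices of $V$ at which the total current is odd, and its weight is
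\[
w_B(\xi)=\prod_{e\in E}\frac{J_e^{\xi_e}}{\xi_e!}\prod_{v\in V}\frac{B^{\xi_{vg}}}{\xi_{vg}!}.
\]
Let $Z_B(A)$ be the total weight of the currents with source set $A$. Expanding the exponential in the Ising weight gives $\av{x_A}_B=Z_B(A)/Z_B(\emptyset)$.

Fix $B>0$. Let $Q^A$ be the measure on pairs $(\xi_1,\xi_2)$, with respective source sets $A$ and $\emptyset$, that gives each such pair the mass
\[
\frac{w_{2B}(\xi_1)\,w_B(\xi_2)}{Z_{2B}(\emptyset)\,Z_B(\emptyset)} .
\]
Its total mass is $\av{x_A}_{2B}\le1$. In particular $P=Q^\emptyset$ is a probability measure.

An edge is \emph{open} if $\xi_1+\xi_2$ is positive on it. \emph{Clusters} are the components formed by the open edges of $E$; they do not pass through $g$. We write $u\leftrightarrow v$ if $u$ and $v$ are in the same cluster. A cluster, and each of its vertices, is \emph{marked} if an open edge joins the cluster to $g$. Let $T_{uv}$ be the event that $u$ and $v$ lie in distinct marked clusters.

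\begin{lemma}\label{lem:sources}
For distinct $u,v\in V$ we have $\av{x_ux_v}_{2B}-\av{x_ux_v}_B\le2^{3/4}P(T_{uv})^{1/4}$.
\end{lemma}

\begin{lemma}\label{lem:AKN}
We have $\sum_{e\in F}P(T_e)\le4\sqrt{3Bn|F|}\,/\sinh b$.
\end{lemma}

\begin{lemma}\label{lem:field}
For $u\in V$, $B>0$ and $r\ge1$,
\[
\av{x_u\,|\,\ux\equiv+1\text{ outside }\Ball_u(r-1)}_B-\av{x_u}_B\le\frac1{Br}.
\]
\end{lemma}

\begin{proof}[Proof of \eqref{eq:rate}]
Each term is nonnegative by Griffiths' inequality. Assume $F\ne\emptyset$ and put $\rho=n/(|F|\sinh^2b)$. By Lemmas \ref{lem:sources} and \ref{lem:AKN} and Jensen's inequality,
\[
\frac1{|F|}\sum_{e\in F}\big[\av{x_e}_{2B}-\av{x_e}_B\big]\le2^{3/4}(4\sqrt3)^{1/4}(\rho B)^{1/8}\le3(\rho B)^{1/8}.
\]
Apply this to the fields $B/2,B/4,\dots$ and sum. Since $3/(2^{1/8}-1)<34$, we get
\begin{equation}\label{eq:holder}
\frac1{|F|}\sum_{e\in F}\big[\av{x_e}_B-\av{x_e}_0\big]\le34(\rho B)^{1/8}.
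\end{equation}
For $e=\{u,v\}$, let $\av{\,\cdot\,}^+_B$ be $\av{\,\cdot\,}_B$ conditioned as in the definition of $\nu^r_{e,+}$. The function $x_u+x_v-x_ux_v$ is increasing. Hence Griffiths' inequality, FKG and Lemma \ref{lem:field} give
\[
\nu^r_{e,+}(x_e)\le\av{x_e}^+_B\le\av{x_e}_B+\sum_{z\in\{u,v\}}\big[\av{x_z}^+_B-\av{x_z}_B\big]\le\av{x_e}_B+\frac2{Br}.
\]
Combine this with \eqref{eq:holder} and take $B=\rho^{-1/9}r^{-8/9}$. The average over $F$ is then at most $36(\rho/r)^{1/9}$, as claimed.
\end{proof}

\subsection{The symmetric mixture}

We return to $J_e\equiv\beta$. Let $\pi^{\sym}$ be the average of $\pi$ and its image under $\ux\mapsto-\ux$. The first lemma says that the energy controls the law of the spins up to a global sign.

\begin{lemma}\label{lem:Leb}
Let $r>t$ and $|\Ball_i(t)|\le K$, and put $C_K=(2/\tanh\beta)^K$. For any probability measure $\pi$ on spin configurations,
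\[
\|(\pi\gamma_i^r)^{\sym}-\nu^r_{i,1/2}\|_{i,t}\le C_K\sum_{e\subseteq\Ball_i(t)}\big[\nu^r_{i,+}(x_e)-\pi\gamma_i^r(x_e)\big].
\]
\end{lemma}

The next two lemmas say that admissible measures are approximately Gibbs and have the correct energy. In both, $\{G_n\}$ converges locally and $\{\pi_n\}$ is admissible.

\begin{lemma}\label{lem:Gibbs}
Fix $r\ge1$. For any functions $f_i:\{+1,-1\}^{\Ball_i(r)}\to[-1,1]$, which may depend on $n$,
\[
\pi_n\Big(\Big|\sum_{i\in V_n}(f_i-\gamma_i^rf_i)\Big|\Big)=o(n).
\]
In particular $\sum_i\|\pi_n-\pi_n\gamma_i^r\|_{i,t}=o(n)$ for $t\le r$.
\end{lemma}

\begin{lemma}\label{lem:energy}
Let $F_n\subseteq E_n$ be such that each vertex belongs to at most $K$ edges of $F_n$. Then for every $r\ge1$,
\[
\limsup_{n\to\infty}\frac1n\sum_{e\in F_n}\big[\nu^r_{e,+}(x_e)-\pi_n(x_e)\big]\le C(\beta,K)\,r^{-1/9}.
\]
\end{lemma}

A \emph{local function} $f$ is a bounded, isomorphism-invariant function of a rooted ball of fixed radius and of the spins in it. We write $f_i$ for its value at the ball about $i$. It is \emph{even} if it is invariant under $\ux\mapsto-\ux$.

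\begin{prop}\label{prop:even}
If $\{\pi_n\}$ is admissible, then $\pi_n^{\sym}$ converges locally in probability to $\frac12(\nu_++\nu_-)$. Consequently $\frac1n\sum_i\pi_n(f_i)\to\E\,\nu_+(f_o)$ for every even local function $f$.
\end{prop}

\begin{proof}
Fix $r>t\ge1$ and $K$, and let $W=\{i:|\Ball_i(2t)|\le K\}$. For an edge $e$, let $w_e$ be the number of $i\in W$ with $e\subseteq\Ball_i(t)$. Any two such vertices are within distance $2t$, so $w_e\le K$. If $w_e\ge1$, the endpoints of $e$ have degree at most $K$. Thus Lemma \ref{lem:energy} applies to each of the sets $F_{n,\ell}=\{e:w_e\ge\ell\}$, $1\le\ell\le K$.

For $e\subseteq\Ball_i(t)$, Griffiths' inequality gives $\nu^r_{i,+}(x_e)\le\nu^{r-t}_{e,+}(x_e)$. By Lemmas \ref{lem:Leb} and \ref{lem:Gibbs},
\begin{align}
\sum_{i\in W}\|\pi_n^{\sym}-\nu^r_{i,1/2}\|_{i,t}
&\le C_K\sum_{i\in W}\sum_{e\subseteq\Ball_i(t)}\big[\nu^r_{i,+}(x_e)-\pi_n(x_e)\big]+o(n)\nonumber\\
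&\le C_K\sum_{\ell=1}^K\sum_{e\in F_{n,\ell}}\big[\nu^{r-t}_{e,+}(x_e)-\pi_n(x_e)\big]+o(n).\label{eq:chain}
\end{align}
Divide by $n$. Let $n\to\infty$ and then $r\to\infty$, using Lemma \ref{lem:energy}. Finally let $K\to\infty$, using \eqref{eq:tight}. This proves the first claim.

For even $f$ we have $\pi_n(f_i)=\pi_n^{\sym}(f_i)$ and $\nu^r_{i,1/2}(f_i)=\nu^r_{i,+}(f_i)$. The second claim follows, since $\frac1n\sum_i\nu^r_{i,+}(f_i)\to\E\,\nu^r_{o,+}(f_o)$, and this tends to $\E\,\nu_+(f_o)$ as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part I, and of \eqref{eq:rate2}]
Part I is Proposition \ref{prop:even} for $\pi_n=\mu_n=\mu_n^{\sym}$. For \eqref{eq:rate2} we may assume $t\ge1$. Take $K=(\Delta+1)^{2t}$, so that $W=V$. Since $\mu\gamma_i^r=\mu$, the bound \eqref{eq:chain} holds for $\mu$ without the $o(n)$ terms. Now apply \eqref{eq:rate} and use $r-t\ge r/(t+1)$.
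\end{proof}

\subsection{The conditioned measure}

Convergence to $\nu_+$ can be read off from the magnetization alone.

\begin{lemma}\label{lem:crit}
Let $\{\pi_n\}$ be admissible.
\begin{enumerate}
\item[(i)] For every $r$ and all sets $S_n\subseteq V_n$, we have $\pi_n\big((|M_{S_n}|-m^r(S_n))_+\big)=o(n)$.
\item[(ii)] $\pi_n$ converges locally in probability to $\nu_+$ if and only if $\pi_n(M)/n\to\bm$.
\end{enumerate}
\end{lemma}

\begin{prop}\label{prop:mag}
If $\{G_n\}$ is indivisible at $\beta$ and $\{\pi_n\}$ is admissible, then $\pi_n\big(\big||M|/n-\bm\big|\big)\to0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:crit}(i) and \eqref{eq:mbar}, $\pi_n((|M|/n-\bm)_+)\to0$. It therefore suffices to show that $\liminf_n\pi_n(|M|)/n\ge\bm$.

Fix $\delta>0$, and take $\lambda$ from Definition \ref{def:indiv}. Choose $\eta\in(0,\delta)$ such that $\prob(0<m_o\le\eta/\tanh\beta)<\lambda\delta$. For a large radius $r$, define
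\[
Y_i=\gamma_i^rx_i,\qquad s_i=\ind\{Y_i>\eta\}-\ind\{Y_i<-\eta\},\qquad \chi_i=\ind\{s_j\ne s_i\text{ for some }j\sim i\}.
\]
Then $|Y_i|\le m_i^r$, and both $|Y_i|$ and $\chi_i$ are even local functions.

On the limit graph, $\nu_+(Y_j)=m_j$ and $Y_j\le m_j^r$. Hence $\nu_+(|Y_j-m_j|)\le2(m_j^r-m_j)\to0$ as $r\to\infty$. For neighbours $i,j$, Griffiths' inequality gives $m_j\ge\nu_+(x_ix_j)m_i\ge m_i\tanh\beta$. So if $m_o=0$, then $m_j=0$ throughout $\Ball_o(1)$. If $m_o>\eta/\tanh\beta$, then $m_j>\eta$ throughout $\Ball_o(1)$. In both cases $\nu_+(\chi_o)\to0$ as $r\to\infty$. We may therefore fix $r$ so large that $\E\,\nu_+(\chi_o)<\lambda\delta$ and the implication in Definition \ref{def:indiv} holds.

Let $S=\{i:s_i=1\}$, so that $|\partial S|\le\sum_i\chi_i$. By Proposition \ref{prop:even} and Markov's inequality, $\pi_n(|\partial S|>\lambda n)\le\delta$ for large $n$. Indivisibility then gives
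\[
\pi_n\big(\min\{m^r(S),m^r(V_n\setminus S)\}\big)\le2\delta n .
\]
The positive parts of the $Y_i$ sum to at most $m^r(S)+\eta n$, and the negative parts to at most $m^r(V_n\setminus S)$. Therefore
\[
\Big|\sum_iY_i\Big|\ge\sum_i|Y_i|-2\eta n-2\min\{m^r(S),m^r(V_n\setminus S)\}.
\]
By Proposition \ref{prop:even}, $\frac1n\sum_i\pi_n(|Y_i|)\to\E\,\nu_+(|Y_o|)\ge\bm$. By Lemma \ref{lem:Gibbs}, $\pi_n(|M-\sum_iY_i|)=o(n)$. Altogether $\liminf_n\pi_n(|M|)/n\ge\bm-6\delta$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part II]
We first check that $\mu_n(M=0)\to0$, as in \cite[Lemma 4.1]{MMS}. By \eqref{eq:tight} there is $K$ such that, for large $n$, at least $n/2$ vertices have degree less than $K$. They contain an independent set of size at least $n/(2K)$. Given all other spins, the spins in this set are independent, and each takes either value with probability at least $1/(1+e^{2\beta K})$. The Berry--Esseen theorem gives $\mu_n(M=0)=O(n^{-1/2})$.

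Thus $\mu_n(M>0)\to1/2$, the sequence $\{\mu_{n,+}\}$ is admissible, and $\mu_{n,+}(M)=(1+o(1))\mu_n(|M|)$. The equivalence is now Lemma \ref{lem:crit}(ii). The last assertion is Proposition \ref{prop:mag} for $\pi_n=\mu_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part III]
Let $G_n'$ be obtained by deleting a set $R_n$ of $o(n)$ vertices. A given vertex is within distance $r$ of at most $K$ vertices $i$ with $|\Ball_i(2r)|\le K$. By \eqref{eq:tight}, for each fixed $r$ only $o(n)$ vertices are within distance $r$ of $R_n$. It follows that $G_n'$ has the same local limit as $G_n$. It also follows that, uniformly in $S$, passing from $G_n$ to $G_n'$ changes $m^r(S)$ and $|\partial S|$ by $o(n)$. So if $\{G_n\}$ is indivisible then so is $\{G_n'\}$, and part II applies to it.

Conversely, suppose that $\{G_n\}$ is not indivisible. Negate Definition \ref{def:indiv} with $\lambda=1/k$ and $r=k$, for $k=1,2,\dots$. This gives $\delta>0$, a subsequence, and sets $S_n$ with $|\partial S_n|=o(n)$ such that, for each fixed $r$, both
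\[
a_n=m^r(S_n)\qquad\text{and}\qquad a_n'=m^r(V_n\setminus S_n)
\]
eventually exceed $\delta n$. Along this subsequence delete $R_n=\partial S_n$, and let $\mu_n'$ be the Ising measure on the remaining graph.

No edge now joins $S_n$ to its complement. The magnetizations of the two parts are therefore independent and symmetric, and their product is nonpositive with probability at least $1/2$. By Lemma \ref{lem:crit}(i), their absolute values are at most $a_n$ and $a_n'$, up to errors of mean $o(n)$. Hence
\[
\mu_n'(|M|)\le a_n+a_n'-\tfrac12\min\{a_n,a_n'\}+o(n)\le m^r(V_n)-\tfrac12\delta n+o(n).
\]
By \eqref{eq:mbar}, $\limsup\mu_n'(|M|)/n\le\bm-\delta/2$ along the subsequence. By part II, the conditioned measures on $G_n'$ do not converge to $\nu_+$.
\end{proof}

\section{Proofs of Lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:sources}}

We recall the switching lemma \cite{GHS}, in the nested form of \cite[Lemma 2.2]{ADS}. Let $H'$ be a subgraph of a finite weighted multigraph $H$, and let $a,a'$ be distinct vertices of $H'$. Consider the total weight of the pairs of currents, $\xi_1$ on $H$ and $\xi_2$ on $H'$, which have prescribed source sets and are such that $\xi_1+\xi_2$ connects $a$ to $a'$ within $H'$. This weight is unchanged if both source sets are replaced by their symmetric differences with $\{a,a'\}$. Indeed, fix $\xi_1+\xi_2$ and regard it as a multigraph. Choosing $\xi_2$ amounts to choosing a subset of its edges lying over $H'$, and symmetric difference with a fixed path from $a$ to $a'$ is a bijection between the two families of subsets.

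By the binomial theorem, we may replace each edge $vg$ of weight $2B$ by two parallel edges of weight $B$. Let $H$ be the resulting multigraph, and let $H'$ contain $E$ and one edge from each parallel pair. The parity at $g$ is determined by the other parities, so $g$ can be treated as an ordinary vertex.

Switching with $\{u,v\}$ shows that the $Q^{\{u,v\}}$-mass of the event that $u$ and $v$ are connected within $H'$ equals $\av{x_ux_v}_B$. This event contains $\{u\leftrightarrow v\}$, so
\begin{equation}\label{eq:sw1}
\av{x_ux_v}_{2B}-\av{x_ux_v}_B\le Q^{\{u,v\}}(u\ncon v).
\end{equation}
Switching with $\{v,g\}$ shows that the $P$-probability that $v$ and $g$ are connected within $H'$ equals $\av{x_v}_{2B}\av{x_v}_B$. By GHS, $\av{x_v}_B\ge\frac12\av{x_v}_{2B}$. The same reasoning applies to the subgraph induced by any set $\Lambda\ni v$. Indicating that subgraph by a subscript, we obtain
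\begin{equation}\label{eq:sw2}
\av{x_v}_{\Lambda,2B}^2\le2P_\Lambda(v\text{ is marked}).
\end{equation}

Let $C_u$ be the cluster of $u$. Let $\mathcal E$ be an event determined by $C_u$ and by the currents on the edges meeting $C_u$, including the edges to $g$. Let $A\subseteq\{u\}$. Fix a set $S$ with $u\in S$ and $v\notin S$, and put $\Lambda=V\setminus S$. On the event $\{C_u=S\}$, both currents vanish on the edges between $S$ and $\Lambda$. There is no parity constraint at $g$. The sum over currents therefore factorizes into a sum over $S$ and a sum over $\Lambda$, and the latter is restricted only by its sources. This gives
\begin{align*}
Q^{A\cup\{v\}}(C_u=S,\,\mathcal E)&=Q^A(C_u=S,\,\mathcal E)\,\av{x_v}_{\Lambda,2B},\\
Q^A(C_u=S,\,\mathcal E,\,v\text{ is marked})&=Q^A(C_u=S,\,\mathcal E)\,P_\Lambda(v\text{ is marked}).
\end{align*}
Sum the first identity over $S$ and apply the Cauchy--Schwarz inequality, recalling that $Q^A$ has mass at most $1$. By \eqref{eq:sw2} and the second identity,
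\begin{equation}\label{eq:CS}
Q^{A\cup\{v\}}(u\ncon v,\,\mathcal E)\le\big[2\,Q^A(u\ncon v,\,\mathcal E,\,v\text{ is marked})\big]^{1/2}.
\end{equation}
We use \eqref{eq:CS} twice. First take $A=\{u\}$ and let $\mathcal E$ be the sure event. Then exchange the roles of $u$ and $v$, and take $A=\emptyset$ and $\mathcal E=\{v\text{ is marked}\}$. We obtain
\[
Q^{\{u,v\}}(u\ncon v)\le\big[2\,Q^{\{u\}}(u\ncon v,\,v\text{ is marked})\big]^{1/2}\le\Big[2\big(2P(T_{uv})\big)^{1/2}\Big]^{1/2}.
\]
Together with \eqref{eq:sw1}, this proves the lemma.\qed

\subsection{Proof of Lemma \ref{lem:AKN}}

Under $P$, condition on the parities of both currents on $E$ and on their values on the edges to $g$. The edges of $E$ are then independent. An edge on which one of the currents is odd is open. Any other edge $e$ is open with probability $1-\cosh^{-2}J_e=\tanh^2J_e$.

Put $p=\tanh^2b$. For each $e\in F$ of the second kind, write the indicator that $e$ is open as the maximum of two independent Bernoulli variables, one of which, $\omega_e$, has parameter $p$. Condition further on the other variable, and on the states of the edges outside $F$. We are left with a set $F'\subseteq F$ of edges whose states $\omega_e$ are i.i.d.\ Bernoulli$(p)$. All other edges are fixed, and those of $F\setminus F'$ are open. The set $A$ of vertices joined to $g$ by an open edge is fixed as well.

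Write $\E'$ for the conditional expectation, and let $N=\sum_{e\in F}\ind(T_e)$. Only closed edges of $F'$ contribute to $N$. We claim that
\begin{equation}\label{eq:AKN}
p\,\E'N\le4\sqrt{p(1-p)|A||F'|}.
\end{equation}
We may assume that $A$ and $F'$ are nonempty.

For a cluster $C$, let $k(C)$ be the number of edges of $F'$ that meet $C$, and let $h(C)$ be the sum of $p-\omega_e$ over these edges. Let $X_e$ be the event that $e$ meets a marked cluster. This event does not depend on $\omega_e$. An edge meets two marked clusters exactly when $T_e$ occurs, and it is then closed. Hence
\[
\sum_{C\text{ marked}}h(C)=\sum_{e\in F'}(p-\omega_e)\ind(X_e)+pN,\qquad\text{and so}\qquad p\,\E'N=\E'\sum_{C\text{ marked}}h(C).
\]

Explore the cluster $C_v$ of a vertex $v$ by revealing, one at a time, the edges of $F'$ that meet the part found so far. When the exploration ends, continue with fresh Bernoulli$(p)$ variables. The partial sums $\Sigma^v_j$ of the revealed values of $p-\omega_e$ form a centred random walk with step variance $p(1-p)$. Moreover $k(C_v)$ is a stopping time, and $h(C_v)=\Sigma^v_{k(C_v)}$.

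Fix $L>0$. Every marked cluster contains a vertex of $A$. By optional stopping in $L^2$,
\[
\E'\sum_{C\text{ marked},\ k(C)\le L}|h(C)|\le\sum_{v\in A}\E'\big|\Sigma^v_{k(C_v)\wedge\lfloor L\rfloor}\big|\le|A|\sqrt{p(1-p)L}.
\]
For a cluster with $k(C)>L$, share $|h(C)|$ equally among the $k(C)$ edges of $F'$ that meet it. Since $\Sigma^v_j/j$ is a reverse martingale, Doob's $L^2$ inequality gives
\[
\E'\sum_{C:\ k(C)>L}|h(C)|\le\sum_{e\in F'}\sum_{v\in e}\E'\sup_{j>L}\frac{|\Sigma^v_j|}{j}\le4|F'|\sqrt{\frac{p(1-p)}L}.
\]
Taking $L=4|F'|/|A|$ proves \eqref{eq:AKN}.

Under $P$, the mean of $\xi_1$ on the edge $vg$ is $2B\av{x_v}_{2B}$, and that of $\xi_2$ is $B\av{x_v}_B$. So $|A|$ has mean at most $3Bn$. Since $(1-p)/p=\sinh^{-2}b$, the lemma follows from \eqref{eq:AKN} and Jensen's inequality.\qed

\subsection{Proof of Lemma \ref{lem:field}}

Let $S_j$ be the set of vertices at distance $j$ from $u$, and put
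\[
d_j=\av{x_u\,|\,\ux\equiv+1\text{ on }S_j}_B-\av{x_u}_B .
\]
By the Markov property, $d_r$ is the quantity to be bounded, and by Griffiths' inequality $d_j$ is nonincreasing in $j$.

Condition the spins of $S_j$ one at a time. If $\av{\,\cdot\,}'$ is the current measure, then conditioning on $x_z=+1$ raises the mean of $x_u$ by
\[
\frac{\av{x_u;x_z}'}{1+\av{x_z}'}\le\av{x_u;x_z}'\le\av{x_u;x_z}_B,
\]
where the last step is GHS. Thus $d_j\le\sum_{z\in S_j}\av{x_u;x_z}_B$. Summing over $j\le r$ and using concavity in $B$,
\[
r\,d_r\le\sum_{z\in V}\av{x_u;x_z}_B=\frac{\partial}{\partial B}\av{x_u}_B\le\frac{\av{x_u}_B}{B}\le\frac1B.\tag*{\qed}
\]

\subsection{Proof of Lemma \ref{lem:Leb}}

Fix a boundary condition $\tau$, and let $\Lambda=\Ball_i(r-1)$. Write $\av{\,\cdot\,}$ for $\nu^r_{i,+}$ and $\av{\,\cdot\,}'$ for $\gamma_i^r(\,\cdot\,|\tau)$. These are Ising measures on $\Lambda$ whose fields satisfy $|h_j'|\le h_j$. For $A\subseteq\Lambda$, put $\delta(A)=\av{x_A}-\av{x_A}'$.

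We recall the argument of \cite{Leb}. Take independent samples $\ux,\ux'$ from the two measures, and set $z_j=x_jx_j'$. Given $z$, the configuration $\ux$ is a ferromagnet with couplings $\beta(1+z_e)\ge0$ and fields $h_j+h_j'z_j\ge0$. Hence both
\[
x_A-x_A'=(1-z_A)x_A\qquad\text{and}\qquad(1-x_ex_e')(x_A-x_A')=(1-z_e)(1-z_A)x_A
\]
have nonnegative mean. The first fact says that $\delta(A)\ge0$. The second says that, for an edge $e\subseteq\Lambda$,
\[
\delta(A)\ge\av{x_Ax_e}\av{x_e}'-\av{x_e}\av{x_Ax_e}'=\av{x_e}\,\delta(A\triangle e)-\av{x_Ax_e}\,\delta(e).
\]
Since $\av{x_e}\ge\tanh\beta$, we get $\delta(A\triangle e)\le[\delta(A)+\delta(e)]/\tanh\beta$.

Every subset $A$ of $\Ball_i(t)$ of even size is the symmetric difference of fewer than $K$ distinct edges of a spanning tree of that ball. By induction,
\[
0\le\delta(A)\le(\tanh\beta)^{-K}\sum_{e\subseteq\Ball_i(t)}\delta(e).
\]
This bound is linear, so it can be averaged over $\tau\sim\pi$. The two measures in the lemma both give mean zero to $x_A$ when $|A|$ is odd. When $|A|$ is even, their means differ by the average of $\delta(A)$. By Fourier inversion, their total variation distance is at most the sum of these differences, and there are at most $2^K$ of them.\qed

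\subsection{Proofs of Lemmas \ref{lem:Gibbs} and \ref{lem:energy}}

Write $D_n=D(\pi_n\|\mu_n)=o(n)$. Both proofs use the entropy inequality
\begin{equation}\label{eq:ent}
\pi_n(X)\le\frac1s\big[D_n+\log\mu_n(e^{sX})\big],\qquad s>0.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:Gibbs}]
The set $\{i:|\Ball_i(2r)|\le K\}$ can be partitioned into $K$ classes so that distinct vertices in a class are at distance greater than $2r$. Let $X$ be the sum of $f_i-\gamma_i^rf_i$ over one class. Under $\mu_n$, condition on the spins outside the balls $\Ball_i(r-1)$ centred in this class. The terms of $X$ are then independent and centred, and each lies in an interval of length $2$. By Hoeffding's lemma, $\mu_n(e^{s|X|})\le2e^{s^2n/2}$.

By \eqref{eq:ent}, $\limsup_n\pi_n(|X|)/n\le s/2$ for every $s>0$, so $\pi_n(|X|)=o(n)$. Sum over the $K$ classes, and then let $K\to\infty$ using \eqref{eq:tight}. For the last assertion, let $f_i$ be the indicator of an event that attains the total variation distance.
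\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Let $X=\sum_{e\in F_n}x_e$. For $0<s<\beta/2$, let a superscript $(s)$ indicate that the coupling on $F_n$ is lowered to $\beta-s$. By Jensen's inequality,
\[
\log\mu_n(e^{-sX})=-\log\mu_n^{(s)}(e^{sX})\le-s\,\mu_n^{(s)}(X).
\]
So \eqref{eq:ent}, applied to $-X$, gives $\pi_n(X)\ge\mu_n^{(s)}(X)-o(n)$. Since $|F_n|\le Kn$, the bound \eqref{eq:rate} with $b=\beta/2$ gives
\[
\mu_n^{(s)}(X)\ge\sum_{e\in F_n}\nu^{r,(s)}_{e,+}(x_e)-C(\beta,K)\,n\,r^{-1/9}.
\]
It remains to remove the superscript. Suppose that the balls of radius $r$ about both endpoints of $e$ have at most $L$ vertices. Then the derivative of $\nu^{r,(s)}_{e,+}(x_e)$ in $s$ is a sum of at most $2KL$ nonzero covariances, each of absolute value at most $1$. Hence $|\nu^{r,(s)}_{e,+}(x_e)-\nu^r_{e,+}(x_e)|\le2KLs$. The other edges of $F_n$ number at most $K\,\#\{i:|\Ball_i(r)|>L\}$. Let $n\to\infty$, then $s\to0$, and then $L\to\infty$, using \eqref{eq:tight}.
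\end{proof}

\subsection{Proof of Lemma \ref{lem:crit}}

Part (i) is Lemma \ref{lem:Gibbs} for $f_i=x_i\ind\{i\in S_n\}$, combined with $|\gamma_i^rx_i|\le m_i^r$. The ``only if'' half of (ii) follows from Definition \ref{def:conv} with $t=0$ and from \eqref{eq:mbar}.

For the other half, fix $r>t$ and $K$. Let $W=\{i:|\Ball_i(2t)|\le K\}$, and let $w_j\le K$ be the number of $i\in W$ with $j\in\Ball_i(t)$. The measure $\nu^r_{i,+}$ dominates $\pi_n\gamma_i^r$, and $\nu^r_{i,+}(x_j)\le m_j^{r-t}$ for $j\in\Ball_i(t)$. By \eqref{eq:mono} and Lemma \ref{lem:Gibbs},
\[
\sum_{i\in W}\|\pi_n-\nu^r_{i,+}\|_{i,t}\le\frac12\sum_jw_j\big[m_j^{r-t}-\pi_n(x_j)\big]+o(n).
\]
By Lemma \ref{lem:Gibbs} again, we may replace $\pi_n(x_j)$ by $\pi_n(\gamma_j^{r-t}x_j)$ at a total cost of $o(n)$. Every bracket is then nonnegative, so we may bound $w_j$ by $K$. Undoing the replacement, the right-hand side is at most
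\[
\frac K2\big[m^{r-t}(V_n)-\pi_n(M)\big]+o(n).
\]
Divide by $n$, and let $n$, $r$ and $K$ tend to infinity in this order.\qed

\section{Proof of Theorem \ref{thm:cons}}

\emph{(a)} For $r>t$, consider the even local function
\[
f_i(\ux)=\min_{\pm}\|\gamma_i^r(\,\cdot\,|\ux)-\nu^r_{i,\pm}\|_{i,t}.
\]
Let $q$ be the $\pi_n$-probability that the minimum is attained only by the minus sign. By convexity, $\|\pi_n\gamma_i^r-\nu^r_{i,q}\|_{i,t}\le\pi_n(f_i)$. By Proposition \ref{prop:even} and \eqref{eq:mono},
\[
\lim_{n\to\infty}\frac1n\sum_i\pi_n(f_i)=\E\,\nu_+(f_o)\le\E\min\Big\{1,\ \frac12\sum_{j\in\Ball_o(t)}\big[\nu^r_{o,+}(x_j)-m_j\big]\Big\}.
\]
The right-hand side tends to $0$ as $r\to\infty$. Together with Lemma \ref{lem:Gibbs}, this proves the first assertion. The second follows from Proposition \ref{prop:mag} and Lemma \ref{lem:crit}(ii), since $M=|M|$ under $\pi_n$.

\medskip\noindent\emph{(b)} Suppose that the first bound fails for every $c>0$. Then along a subsequence the event in question has probability $e^{-o(n)}$. Conditioning $\mu_n$ on it gives an admissible sequence, which contradicts Proposition \ref{prop:mag}.

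Suppose that the second bound fails for every $c>0$. After possibly changing the signs of the $f_i$, there is a subsequence along which the event $\{\sum_i[f_i-\mu_{n,+}(f_i)]\ge\ve n\}$ has $\mu_{n,+}$-probability $e^{-o(n)}$. Let $\pi_n$ be $\mu_{n,+}$ conditioned on this event. By (a), both $\pi_n$ and $\mu_{n,+}$ converge locally in probability to $\nu_+$. Thus $\sum_i\|\pi_n-\mu_{n,+}\|_{i,t}=o(n)$. This contradicts $\sum_i[\pi_n(f_i)-\mu_{n,+}(f_i)]\ge\ve n$.

\medskip\noindent\emph{(c)} Put
\[
u_n(\beta)=\frac1n\sum_{e\in E_n}\mu_n(x_e),\qquad u_n^r(\beta)=\frac1n\sum_{e\in E_n}\nu^r_{e,+}(x_e).
\]
By uniform sparsity, $|E_n|/n$ is bounded and $u_n^r$ converges pointwise to
\[
U^r(\beta)=\frac12\,\E\sum_{j\sim o}\nu^r_{\{o,j\},+}(x_ox_j).
\]
By dominated convergence, $U^r$ is continuous and decreases to $U$ as $r\to\infty$. By \eqref{eq:rate}, $0\le u_n^r-u_n\le C(r\sinh^2\beta)^{-1/9}$, with $C$ independent of $n$, $r$ and $\beta$. It follows that $u_n\to U$ and that
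\[
0\le U^r(\beta)-U(\beta)\le C(r\sinh^2\beta)^{-1/9}.
\]
So $U$ is a locally uniform limit of continuous functions on $(0,\infty)$. It is also continuous at $0$, because $0\le U\le U^1$ and $U^1(0)=0$. The claim about the partition function follows from $\frac1n\log Z_n(\beta,0)=\log2+\int_0^\beta u_n$ and bounded convergence.

Finally, $\bm$ is a decreasing limit of continuous nondecreasing functions of $\beta$, so it is nondecreasing and right-continuous. Suppose that $\{G_n\}$ is indivisible at $\beta$ and that $2\ve=\bm(\beta)-\bm(\beta-)>0$. Let $\beta'<\beta$. By Lemma \ref{lem:crit}(i), the event $\{|M|/n\le\bm(\beta)-\ve\}$ has probability tending to $1$ at inverse temperature $\beta'$. At inverse temperature $\beta$, its probability is therefore at least $\frac12e^{-2(\beta-\beta')|E_n|}$ for large $n$. For $\beta'$ close to $\beta$ this contradicts (b).\qed

\end{document}
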